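\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\title[Twisted traces on Hall algebras]{Twisted traces on Hall algebras of quivers with potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}

\newcommand{\X}{\mathcal{X}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\dd}{\underline{d}}
\newcommand{\ua}{\underline{a}}
\newcommand{\ub}{\underline{b}}
\newcommand{\BPS}{\mathrm{BPS}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}
\maketitle

\begin{abstract}
To any quiver with potential and any dimension vector we attach a finite multiset, the spectrum of a twisted cocenter of the Hall algebra. It does not depend on a stability condition. We show that the dimension of BPS cohomology for every generic stability condition is the number of points of this spectrum which are integral for a corresponding valuation. This is a wall-crossing formula without cancellations, and it implies that the dimension never increases along the attractor flow. We then apply it to preprojective K-theoretic Hall algebras and prove that the XXZ Bethe ansatz is complete for every quiver, for generic parameters and under explicit lower bounds on the framing. The solutions are counted by Euler characteristics of Nakajima varieties and, for generic highest weights, by a product formula in the Kac polynomials.
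\end{abstract}

\section{Introduction}

\subsection{Hall algebras and their generators}
Let $Q$ be a quiver with vertex set $I$, let $W$ be a potential, and let $\X(d)=R(d)/G(d)$ be the stack of representations of dimension $d$. The cohomological Hall algebra \cite{KS} and the K-theoretic Hall algebra \cite{P1} have graded pieces
\[H(d)=H^\cdot\big(\X(d),\varphi_{\Tr W}\C\big)\quad\text{and}\quad H(d)=K_0\big(\mathrm{MF}_T(\X(d),W)\big)_\Q,\]
respectively, where $T$ is a torus preserving $W$.

Generators for these algebras are usually extracted with the help of extra structure. Davison--Meinhardt \cite{DM} choose a generic stability condition $\theta$ and use a perverse filtration; their generators are the finite dimensional spaces $\BPS^\theta_d$. P\u adurariu \cite{P} uses semi-orthogonal decompositions and a coproduct to find generators for a quotient of the K-theoretic Hall algebra of a symmetric quiver. He asks for versions which allow stability conditions and torus actions.

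We describe the generators using only the product and the action of tautological classes. The description allows arbitrary quivers and treats all stability conditions at once.

\subsection{The twisted cocenter}
Let $H(e,f)$ be the group attached to $\X(e)\times\X(f)$, let $\tau:H(e,f)\to H(f,e)$ be the exchange of factors, and let $m_{e,f}:H(e,f)\to H(e+f)$ be the Hall product. Let $K$ be an extension of the coefficient field $k$, and let $z\in (K^*)^I$ satisfy $z^d=1$. The \emph{twisted cocenter} $C_d(z)$ is the quotient of $H(d)\otimes K$ by the span of the elements
\begin{equation}\label{comm}
[y]_{e,f}:=m_{e,f}(y)-z^e\,m_{f,e}\big(\tau(L_{e,f}\,y)\big),\qquad y\in H(e,f),
\end{equation}
for all $e,f\neq0$ with $e+f=d$. In cohomology $L_{e,f}=1$, and in K-theory it is a line bundle as in Subsection \ref{theories}. A linear form on $C_d(z)$ is a \emph{twisted trace}. Tautological classes act on $C_d(z)$ by the projection formula.

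Write $d=nd_0$ with $d_0$ indivisible, and let $\chi$ be the Euler form of $Q$. Consider the irreducible variety
\[Z_d:=\Big\{z\in(\C^*)^I\ \Big|\ (-1)^{(n-1)\chi(d_0,d_0)}z^{d_0}=\exp(2\pi\sqrt{-1}/n)\Big\}.\]

Suppose that $K$ has a discrete valuation $\val:K^*\to\Q$ which is trivial on $k$, with valuation ring $\OO$. Then $\theta(e):=\val(z^e)$ is a stability condition with $\theta(d)=0$. Let $C_d^\OO(z)$ be the quotient of $H(d)\otimes\OO$ by the elements \eqref{comm} with $\theta(e)\geq0$. It is a model of $C_d(z)$ over $\OO$. Let $H^\theta(d)$ be the group attached to the $\theta$-semistable locus, and let $u$ be the first Chern class of the determinant line bundle on $\X(d)$.

\begin{thm}\label{thm1}
Let $(Q,W)$ be any quiver with potential, and assume that $\theta=\val(z)$ is generic for $d$.

(a) If $d$ is indivisible, then the completion of $C_d^\OO(z)$ is isomorphic to the completion of $H^\theta(d)\otimes\OO$. This holds in cohomology and in equivariant K-theory.

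(b) In cohomology, for any $d$ and any $z\in Z_d(K)$, the completion of $C^\OO_d(z)/u$ is isomorphic to $\BPS^\theta_d\otimes\widehat{\OO}$.
\end{thm}

Part (a) concerns the whole K-theoretic Hall algebra and needs no K\"unneth assumption.

\subsection{Wall-crossing as a spectral decomposition}
We work in cohomology. Let $F=\C(Z_d)$, let $z\in Z_d(F)$ be the generic point, and put
\[B_d:=C_d(z)/u.\]
This is a module over the ring of polynomials in the Chern roots $x_{i,1},\dots,x_{i,d_i}$ which are symmetric for each $i\in I$. Every $\theta\in\Q^I$ with $\theta(d)=0$ defines a valuation on $F$ by
\[\val_\theta\Big(\sum c_ez^e\Big)=\min\{\theta(e)\mid c_e\neq0\},\]
where $e$ runs over representatives of $\mathbb{Z}^I/\mathbb{Z}d_0$. We extend it to $\overline F$ in any way. Let $\kappa(e):=\chi(d,e)-\chi(e,d)$. The attractor flow moves $\theta$ in the direction of $-\kappa$.

\begin{thm}\label{thm2}
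For any $(Q,W)$ and any $d$, the space $B_d$ is finite dimensional over $F$. Let $\Sigma_d$ be its support over $\overline F$, counted with multiplicities. For every $\theta$ generic for $d$,
\[\dim \BPS^\theta_d=\#\big\{x\in\Sigma_d\ \big|\ \val_\theta(x_{i,j})\geq0\text{ for all }i,j\big\}.\]
Moreover, $\dim\BPS_d^{\theta+r\kappa}$ is a nondecreasing function of those $r\in\Q$ for which $\theta+r\kappa$ is generic. It equals $\dim B_d$ for $r\gg0$, and it equals the multiplicity of $0$ in $\Sigma_d$ for $r\ll0$.
\end{thm}

In particular, the dimension in an attractor chamber is a lower bound for the dimension in every chamber. These are statements about total dimensions rather than Euler characteristics, and no purity is assumed.

For example, take two vertices, $m$ arrows from the first to the second and $l<m$ arrows back, with $W=0$ and $d=(1,1)$. Then $B_d=F[x]/(x^m-z_1(-x)^l)$. The $m-l$ nonzero points of $\Sigma_d$ are integral exactly when $\theta_1>0$. They account for the difference between the two moduli spaces, which are vector bundles over $\mathbb P^{m-1}$ and $\mathbb P^{l-1}$.

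\subsection{The Bethe ansatz for preprojective Hall algebras}\label{introbethe}
Let $Q$ be any quiver; loops and multiple arrows are allowed. Its tripled quiver $\widetilde Q$ has the arrows $\alpha$ of $Q$, their opposites $\alpha^*$, and a loop $\omega_i$ at each vertex. Give these arrows parameters with $t_{\omega_i}=q$ and $t_\alpha t_{\alpha^*}=q^{-1}$, and put
\begin{equation}\label{zeta}
\zeta_{ij}(x,x'):=\frac{\prod_{\alpha:i\to j}(x'-t_\alpha x)}{(x'-x)^{\delta_{ij}}},
\end{equation}
where the product is over arrows of $\widetilde Q$. Let $v,w\in\N^I$. The XXZ Bethe equations have $v_i$ unknowns of color $i$, called roots. There is one equation for each root $x$; if $x$ has color $i$, it is
\begin{equation}\label{bethe}
z_i\prod_{l=1}^{w_i}\frac{x-a_{il}}{x-b_{il}}\ \prod_{x'}\frac{\zeta_{ji}(x',x)}{\zeta_{ij}(x,x')}=1.
\end{equation}
Here $x'$ runs over the other roots and $j$ is the color of $x'$. A tuple of roots is \emph{admissible} if the roots are nonzero and none of the linear factors in \eqref{bethe} vanishes. We count solutions up to permutations of roots of the same color.

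Nekrasov--Shatashvili \cite{NS} proposed that, for $b_{il}=qa_{il}$, these equations describe the spectrum of the quantum K-theory of the Nakajima variety $M(v,w)$; see \cite{AO}. The completeness problem asks whether the number of admissible solutions is the expected one. Let $A_e$ be the Kac polynomial of $Q$ in dimension $e$.

\begin{thm}\label{thm3}
Let $Q$ be any quiver. In each of the following cases, for generic values of the free parameters, all admissible solutions of \eqref{bethe} are simple.

(a) If $b_{il}=qa_{il}$ and $w_i\geq 2v_i$ for all $i$, their number is the Euler characteristic of $M(v,w)$.

(b) If the $b_{il}$ are free parameters and $w_i\geq v_i$ for all $i$, their number is the coefficient of $y^v$ in
\[\prod_{e\in\N^I\setminus 0}(1-y^e)^{-(w\cdot e)A_e(1)}.\]
\end{thm}

The proof identifies the twisted cocenter of a framed K-theoretic Hall algebra with the space of functions on the admissible solutions. The main difficulty is to rule out twisted traces supported at non-admissible points. Such a trace would come from an attractor state of a graded version of $\widetilde Q$, and Theorem \ref{thm2} shows that there are none.

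\subsection{Past and future work}
The idea of dividing by twisted commutators is due to Feigin--Jimbo--Miwa--Mukhin \cite{FJMM}. They applied it to a bimodule over the shuffle algebra of quantum toroidal $\mathfrak{gl}_1$, obtained the analogue of Theorem \ref{thm1}(a) for it, and derived the Bethe equations, but did not treat completeness there. Modulo the maximal ideal of $\OO$, Theorem \ref{thm1}(a) reduces to the known Harder--Narasimhan presentation \cite{FR,DM,P1}. The semi-orthogonal decompositions of \cite{P} have been extended to general stacks in \cite{BPT}.

The flow tree formula, conjectured in \cite{AP} and proved in \cite{AB}, computes refined Donaldson--Thomas invariants from attractor invariants. It is an identity between virtual polynomials. Theorem \ref{thm2} concerns the dimensions of the cohomology groups themselves.

Completeness of the Bethe ansatz is known, in various forms, for spin chains of type $A$ \cite{TV,MTV,CLV}; these results do not require our bounds on $w$. Bethe equations for quivers with potential appear in \cite{GLY,CZ}. A different formula for Kac polynomials in terms of shuffle algebras is given in \cite{JN}.

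Three questions remain open here. We prove the K-theoretic form of Theorem \ref{thm1} only for indivisible $d$, which includes all framed dimension vectors. We do not know whether the bounds on $w$ in Theorem \ref{thm3} can be removed. We also do not lift the inequalities of Theorem \ref{thm2} to embeddings of categories.

\subsection{Structure of the paper}
Section \ref{s2} fixes notation and states the results on Hall algebras which we use. Theorems \ref{thm1}, \ref{thm2} and \ref{thm3} are proved in Sections \ref{s3}, \ref{s4} and \ref{s5}, respectively.

\section{Notations and preliminaries}\label{s2}

\subsection{Notations}
We work over $\C$. As in \cite{P,P1}, we assume that $\Tr W$ has no nonzero critical value on any $R(d)$. Its critical points are the representations of the Jacobi algebra. We put $|d|=\sum d_i$, $d\cdot e=\sum d_ie_i$, and $\chi(d,e)=d\cdot e-\sum_{\alpha:i\to j}d_ie_j$.

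For $\theta\in\Q^I$, the slope of $e$ is $\mu(e)=\theta(e)/|e|$. A representation is semistable if it has no subrepresentation of larger slope. An \emph{HN type} of $d$ is a tuple of nonzero dimension vectors with sum $d$ and strictly decreasing slopes. We call $\theta$ \emph{generic for $d$} if $\theta(d)=0$ and $\theta(e)\neq 0$ for all $0<e<d$ not proportional to $d$.

\subsection{Three Hall algebras}\label{theories}
For a tuple $\dd=(d_1,\dots,d_l)$, consider $\prod\X(d_j)$ with the sum of the functions $\Tr W$. We let $H(\dd)$ be one of the following vector spaces over a field $k$.
\begin{enumerate}
\item[(C)] Vanishing cycle cohomology, with $k=\C$. We grade it so that it is ordinary cohomology when $W=0$.
\item[(K)] The rational Grothendieck group of $T$-equivariant matrix factorizations, with $k=\Q$.
\item[(R)] For homogeneous $W$, the $T\times\prod G(d_j)$-equivariant topological K-theory of $\prod R(d_j)$ with supports in $\{\operatorname{Re}\Tr W\leq0\}$, tensored with the fraction field $k$ of the representation ring of $T$. It is $\mathbb Z/2$-graded.
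\end{enumerate}
Theory (R) is needed for Section \ref{s5}, and we prove Theorem \ref{thm1}(a) for it too. We define $H^\theta(\dd)$ in the same way from the product of the semistable loci.

Let $\Lambda(\dd)$ be the cohomology ring of $B\prod G(d_j)$ in case (C), and the representation ring of $\prod G(d_j)$ over $k$ in the other cases. In cases (C) and (R), $H(\dd)$ is a finitely generated $\Lambda(\dd)$-module.

The Hall product merges adjacent entries of $\dd$, and in $m_{e,f}$ the subrepresentation has dimension $e$. It is associative and linear over tautological classes. It preserves parity in cases (C) and (R). In case (C), $m_{e,f}$ has degree $-2\chi(e,f)$, and $H(e,f)=H(e)\otimes H(f)$ by the Thom--Sebastiani theorem.

In cases (K) and (R), fix a symmetric integer matrix $(c_{ij})$. Put $L_{e,f}=\prod (x/x')^{c_{ij}}$, where $x$ runs over the Chern roots of the first factor, $x'$ runs over those of the second, and $i,j$ are their colors. Then $L$ is multiplicative in each argument and $L_{e,f}L_{f,e}=1$.

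\subsection{Harder--Narasimhan decompositions}
The following statement is known.

\begin{prop}\label{hn}
For every $\theta$ there are subspaces $H^\circ(\dd)\subset H(\dd)$ which map isomorphically onto $H^\theta(\dd)$, such that the Hall products
\[\bigoplus_{\ua}H^\circ(\ua)\to H(e),\qquad \bigoplus_{\ua,\ub}H^\circ(\ua,\ub)\to H(e,f)\]
are isomorphisms. Here $\ua$ and $\ub$ run over the HN types of $e$ and $f$. The summands for which some type has at least two terms span the kernel of restriction to the semistable locus.
\end{prop}

\begin{proof}
Each Harder--Narasimhan stratum $S$ of a product of stacks $\X(d_j)$ is closed in an open union $U$ of strata, and it is an affine bundle stack over a product of semistable loci. It suffices to know that the sequences
\[0\to H(S)\to H(U)\to H(U\setminus S)\to0\]
are exact, for then any choice of sections works. In case (C), see \cite[Theorems B and D and their proofs]{DM}. In case (K), this follows from the semi-orthogonal decompositions of \cite[Theorem 2.10]{HL} and \cite[Proposition 2.1]{P1}.

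In case (R) we use the argument of Atiyah--Bott. The cocharacter defining $S$ grades $H(S)$, and an extreme term of the Euler class of the normal bundle is a unit. Multiplication by the Euler class is therefore injective, and so is the Gysin map.
\end{proof}

\subsection{The PBW theorem}\label{pbw}
Consider case (C), and let $\theta$ be generic for $d=nd_0$. If stable representations of dimension $d$ exist, then $\BPS^\theta_d$ is the cohomology of $\varphi_{\Tr W}IC$ on the coarse moduli space of semistable representations. Otherwise it is zero.

Let $A=\bigoplus_j H^\theta(jd_0)$ be the semistable Hall algebra, considered only in dimensions at most $d$. We use the sign rule
\[\varepsilon(a,b)=(-1)^{\deg a\deg b+\chi(e,f)}\qquad\text{for }a\in A_e,\ b\in A_f.\]
By \cite[Theorems A and C]{DM}, each $A_e$ with $e\neq0$ contains a free $\C[u]$-submodule $V_e\cong\BPS_e^\theta\otimes\C[u]$. Moreover, $A$ has an exhaustive increasing filtration, bounded below, whose associated graded is the free $\varepsilon$-commutative algebra on $V=\bigoplus V_e$. The rule $\varepsilon$ is the sign rule of \cite{DM} written in our unshifted grading.

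\section{Degenerations of the twisted cocenter}\label{s3}

In this section we prove Theorem \ref{thm1}. Let $\pi$ be a uniformizer of $\OO$. Let $J\subset H(d)\otimes\OO$ be the $\OO$-span of the elements $[y]_{e,f}$ with $\theta(e)\geq0$, and let $J^+$ be the span of those with $\theta(e)>0$.

\subsection{Moving the cut}
Since $z^d=1$, we have
\begin{equation}\label{skew}
[y]_{e,f}=-z^e\,[\tau(L_{e,f}y)]_{f,e}.
\end{equation}
In particular $C^\OO_d(z)\otimes K=C_d(z)$.

Let $y\in H(a,b,c)$ with $a+b+c=d$, and let $m_{12}$ and $m_{23}$ be the two partial products. Define $y'\in H(b,c+a)$ by rotating $L_{a,b}L_{a,c}\,y$ to $H(b,c,a)$ and applying $m_{23}$. Associativity and the properties of $L$ give
\begin{equation}\label{three}
[m_{12}y]_{a+b,c}=[m_{23}y]_{a,b+c}+z^a[y']_{b,c+a}.
\end{equation}

\begin{prop}\label{cut}
If $\theta(a)>0$ and $\theta(a+b)>0$, then $[m_{12}y]\equiv[m_{23}y]$ modulo $\pi J$.
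\end{prop}

\begin{proof}
If $\theta(b)\geq0$, the last term of \eqref{three} lies in $z^aJ$. If $\theta(b)<0$, it lies in $z^{a+b}J$ by \eqref{skew}.
\end{proof}

Let $S^+=\bigoplus H^\circ(\dd)$, where $\dd=(d_1,d_2,\dots)$ runs over the HN types of $d$ with at least two terms. For $y\in H^\circ(\dd)$, we define $[y]\in J^+$ by first mapping $y$ to $H(d_1,d-d_1)$.

\begin{prop}\label{pos}
We have $J^+\subset \OO[S^+]+\pi J$.
\end{prop}

\begin{proof}
We show that the right hand side contains $[y]_{e,f}$ whenever $\theta(e)>0$, by descending induction on the pair $(\mu(e),|e|)$ in the lexicographic order. By Proposition \ref{hn} we may assume that $y$ comes from $H^\circ(\ua,\ub)$.

If $\ua$ has at least two terms, then $\mu(a_1)>\mu(e)>0$. Proposition \ref{cut} replaces $e$ by $a_1$, and the induction hypothesis applies.

Suppose that $\ua=(e)$ and $\mu(b_1)\geq\mu(e)$. Then $\theta(e+b_1)>0$, so $e+b_1\neq d$. Proposition \ref{cut} replaces $e$ by $e+b_1$, which is again larger in our order.

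In the remaining case $(e,\ub)$ is an HN type of $d$, so $y$ comes from $S^+$.
\end{proof}

\subsection{Relations of slope zero}
Here we are in case (C) and $z\in Z_d(K)$. Let $\sigma$ be the automorphism of $A$ which acts on $A_{jd_0}$ by $\exp(2\pi\sqrt{-1}\,j/n)$. The Hochschild complex of $A$ twisted by $\sigma$ ends with $A^{\otimes3}\to A^{\otimes 2}\to A$, where
\begin{align*}
\partial_1(a\otimes b)&=ab-\varepsilon(a,b)\,b\,\sigma(a),\\
\partial_2(a\otimes b\otimes c)&=ab\otimes c-a\otimes bc-\varepsilon(a,bc)\,b\otimes c\,\sigma(a).
\end{align*}
We take its part of total dimension $d$. Since $j(n-j)\equiv j(n-1)$ modulo $2$, the definition of $Z_d$ shows that $\partial_1$ is the restriction of \eqref{comm} to the semistable locus.

\begin{prop}\label{hh}
We have $A_d=V_d\oplus\operatorname{im}\partial_1$ and $\ker\partial_1=\operatorname{im}\partial_2+V_d\otimes1$.
\end{prop}

\begin{proof}
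The twisted Hochschild homology of $\operatorname{Sym}V$ is computed by the Koszul complex $\bigwedge^\cdot V\otimes\operatorname{Sym}V$ of the map $1-\sigma:V\to V$, formed with the sign rule $\varepsilon$. This map is invertible on $V_{jd_0}$ for $0<j<n$ and is zero on $V_d$. So in dimension $d$ the homology is $V_d$ in degree $0$ and $V_d\otimes1$ in degree $1$. The elements of $V_d\otimes1$ are cycles for $A$ as well. Both claims now follow from the spectral sequence of the filtration in Subsection \ref{pbw}.
\end{proof}

Choose a subspace $S^0\subset\bigoplus_{\theta(e)=0}H(e,f)$ which is mapped isomorphically onto $\operatorname{im}\partial_1$ by restriction followed by $\partial_1$.

\begin{prop}\label{zero}
We have $J=\OO[S^0]+J^++\pi J$.
\end{prop}

\begin{proof}
Let $\theta(e)=0$. We first check that $[y]_{e,f}\in J^+$ if $y$ restricts to zero in $A_e\otimes A_f$. By Proposition \ref{hn} and \eqref{skew}, we may assume that $y\in m_{12}H(a,b,f)$ with $\theta(a)>0$. The first term on the right of \eqref{three} is then in $J^+$. By \eqref{skew}, the second is in $z^eJ^+=J^+$.

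We thus obtain a linear map $\Phi:(A\otimes A)_d\to J/(J^++\pi J)$, defined to be zero on $A_d\otimes1$ and $1\otimes A_d$. It vanishes on $\operatorname{im}\partial_2$ by \eqref{three}, and by \eqref{skew} when the last tensor factor is $1$. By Proposition \ref{hh} it vanishes on $\ker\partial_1$. Its image is therefore the image of $S^0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
In part (a), put $P=H^\circ(d)$ and $S^0=0$; here $J=J^+$. In part (b), let $P\subset H^\circ(d)$ be the lift of $V_d$. Put $S=S^+\oplus S^0$ and consider
\[(P\oplus S)\otimes\OO\to H(d)\otimes\OO,\qquad (p,y)\mapsto p+[y].\]
Modulo $\pi$, the restriction of this map to $S^+$ is the Hall product. By Propositions \ref{hn} and \ref{hh}, the map is an isomorphism modulo $\pi$. Both modules are free, so it is an isomorphism modulo $\pi^N$ for every $N$.

Propositions \ref{pos} and \ref{zero} give $J=\OO[S]+\pi J$, hence $J=\OO[S]+\pi^NJ$. Therefore
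\[P\otimes\OO/\pi^N\xrightarrow{\ \sim\ }C_d^\OO(z)/\pi^N\]
for all $N$. This proves (a).

In part (b), $C^\OO_d(z)/\pi\cong V_d\otimes\OO/\pi$ as $\C[u]$-modules. So multiplication by $u$ on the free $\OO/\pi^N$-module $C^\OO_d(z)/\pi^N$ is injective modulo $\pi$. Its cokernel is then free, on lifts of a basis of $V_d/u=\BPS^\theta_d$.
\end{proof}

\section{The spectral wall-crossing formula}\label{s4}

\subsection{Integral points and rescaling}

\begin{prop}\label{disc}
Assume that $\OO$ is complete. Let $\Lambda$ be a finitely generated $k$-algebra, and let $N$ be a finitely generated $\Lambda\otimes\OO$-module whose completion is free of finite rank $\ell$ over $\OO$. Consider the closed points in the support of $N\otimes K$ at which all elements of $\Lambda$ have nonnegative valuation. These points are isolated in the support, and the stalks of $N\otimes K$ at them have total dimension $\ell$.
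\end{prop}

\begin{proof}
Let $\mathcal A$ be the affinoid algebra $(\Lambda\otimes\OO)^{\wedge}\otimes K$. Its maximal ideals are the closed points of $\operatorname{Spec}(\Lambda\otimes K)$ at which $\Lambda$ takes integral values, and the two algebras have the same completed local rings there. The module $(N\otimes K)\otimes_{\Lambda\otimes K}\mathcal A=\widehat N\otimes K$ has dimension $\ell$, so it is the sum of its completed stalks.
\end{proof}

For the rest of the section we are in case (C). For $s\in K^*$, let $D_s$ act on classes of degree $j$ by $s^{\lfloor j/2\rfloor}$. For a tautological class $g$ we have $D_s(g(x)y)=g(sx)D_s(y)$. Since $m_{e,f}$ has degree $-2\chi(e,f)$ and $\kappa(e)=\chi(f,e)-\chi(e,f)$, we get
\begin{multline}\label{scale}
D_s\Big(m_{e,f}(y)-m_{f,e}\tau\big(g(x)y\big)\Big)\\
=s^{-\chi(e,f)}\Big(m_{e,f}(D_sy)-s^{-\kappa(e)}m_{f,e}\tau\big(g(sx)D_sy\big)\Big).
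\end{multline}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $r\in\Q$ be such that $\theta+r\kappa$ is generic; this excludes finitely many values. Embed $(F,\val_\theta)$ in a complete discretely valued field $K$ containing an element $s$ of valuation $r$. Since $\kappa(d_0)=0$, the point $zs^\kappa$ lies in $Z_d(K)$. Its valuation is $\theta+r\kappa$.

By \eqref{scale}, $D_s$ induces an isomorphism $C_d(zs^\kappa)/u\to C_d(z)/u$. It identifies the stalk of the source at $sx$ with the stalk of the target at $x$. Apply Theorem \ref{thm1}(b) and Proposition \ref{disc} to $zs^\kappa$. The closed points of the support of $B_d\otimes K$ with all $\val(x_{i,j})\geq-r$ are isolated, and
\begin{equation}\label{count}
\dim\BPS^{\theta+r\kappa}_d=\#\big\{x\in\Sigma_d\ \big|\ \val_\theta(x_{i,j})\geq-r\text{ for all }i,j\big\}.
\end{equation}
Every closed point of the support of $B_d$ satisfies these inequalities for large $r$, so every closed point is isolated. As $B_d$ is finitely generated over $\Lambda(d)\otimes F$, it is finite dimensional. The other assertions follow from \eqref{count}.
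\end{proof}

\subsection{A vanishing criterion}
We record the consequence of Theorem \ref{thm2} used in Section \ref{s5}. Let $\mathfrak m\subset\Lambda(d)$ be the ideal of classes of positive degree, and let $K=\C((s))$.

\begin{prop}\label{vanish}
Let $\theta\in\mathbb Z^I$ be generic for $d$. Assume that the Jacobi algebra has no $\theta$-semistable representation of dimension $jd_0$ for $1\leq j\leq n$. For each decomposition $d=e+f$ with $e,f\neq0$, let $g_e$ be a formal power series of tautological classes on $\X(e)\times\X(f)$, with coefficients in $K$ and with $\val g_e(0)=\theta(e)$. Then the elements
\[m_{e,f}(y)-m_{f,e}\tau(g_ey),\qquad y\in H(e,f),\]
span $(H(d)/\mathfrak mH(d))\otimes K$.
\end{prop}

\begin{proof}
Vanishing cycles are supported on the critical locus, so $H^\theta(jd_0)=0$, and hence $\BPS^\theta_{jd_0}=0$, for $1\leq j\leq n$. Let $\theta'=\theta-r\kappa$ for a large integer $r$. Theorem \ref{thm2} gives $\BPS^{\theta'}_{jd_0}=0$ for the same $j$, so $H^{\theta'}(d)=0$ by the PBW theorem. By Proposition \ref{hn}, the images of the products $m_{e,f}$ with $\theta'(e)>0$ span $H(d)$.

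The spaces $H(e,f)/\mathfrak mH(e,f)$ are finite dimensional, so we may take each $g_e$ to be a polynomial. By \eqref{scale} we may replace $g_e(x)$ by $s^{-r\kappa(e)}g_e(s^rx)$. For large $r$, all coefficients of this polynomial have valuation at least $\theta'(e)$. The elements with $\theta'(e)>0$ are now integral and reduce modulo $s$ to $m_{e,f}(y)$. Hence they span.
\end{proof}

\section{Completeness of the Bethe ansatz}\label{s5}

\subsection{The framed quiver}
We use the notation of Subsection \ref{introbethe} and treat the two cases of Theorem \ref{thm3} together. It suffices to take the free parameters algebraically independent over $\Q$.

Let $\Gamma$ be obtained from $\widetilde Q$ by adding a vertex $\infty$, arrows $\beta_{il}:\infty\to i$ with parameters $a_{il}$, and arrows $\beta^*_{il}:i\to\infty$ with parameters $b_{il}^{-1}$. With $\omega=\sum\omega_i$, put
\[W=\omega\Big(\sum[\alpha,\alpha^*]+\sum\beta_{il}\beta^*_{il}\Big)\ \text{ in case (a)},\qquad W=\omega\sum[\alpha,\alpha^*]\ \text{ in case (b)}.\]
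The free parameters other than the $z_i$ are coordinates on a torus $T$. It scales each arrow by the inverse of its parameter and preserves $W$.

We use theory (R) for $\Gamma$ with $d=(v,1)$. Scalars act trivially, so we omit the factor of $G(d)$ at $\infty$ and set $x_\infty=1$; this does not affect Proposition \ref{hn} or Section \ref{s3}. The coordinate $z_\infty$ is determined by $z^d=1$. Let $c_{ij}$ be the number of arrows from $i$ to $j$, minus $\delta_{ij}$. Define $\zeta_{ij}$ by \eqref{zeta} for all vertices of $\Gamma$. After rescaling $z_i$ by a constant, the left hand side of \eqref{bethe} is
\begin{equation}\label{lhs}
z_i\prod_{x'}\frac{\zeta_{ji}(x',x)}{\zeta_{ij}(x,x')},
\end{equation}
where $x'$ now also takes the value $x_\infty$. We extend scalars to $\C$ using the chosen values of the parameters, and regard $C_d(z)$ as a coherent sheaf on $\prod_i\operatorname{Sym}^{v_i}\C^*$.

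\subsection{Clusters}
Fix a point $x$ of this space. Let $\Gamma_x$ be the following quiver. Its vertices are $(\infty,1)$ and the pairs $(i,p)$ such that $p$ is a root of color $i$. An arrow $\alpha:i\to j$ of $\Gamma$ gives an arrow $(i,p)\to(j,t_\alpha p)$ whenever both ends are vertices. The multiplicities of the roots form a dimension vector $d_x$. The fixed locus in $R(d)$ of our element of $T\times G(v)$ is the space of representations of $\Gamma_x$ of dimension $d_x$, and $W$ restricts to a potential on $\Gamma_x$.

Since the parameters are independent, the character of $T$ along any unoriented cycle of $\Gamma_x$ is trivial. Hence $T$ acts on the fixed locus through the center of $G(d_x)$.

For a vertex $\nu=(i,p)$ with $i\in I$, let $y_\nu\in\C^*$ be the value of \eqref{lhs} at a root $p$, after replacing each vanishing linear factor in \eqref{zeta} by its first term.

\begin{prop}\label{loc}
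The completion of $H(d)$ at $x$ is the completed group $H(d_x)$ of theory (C) for $\Gamma_x$. Under this identification, the twisted commutators are spanned by the elements
\[m_{e,f}(y)-m_{f,e}\tau(g_ey),\]
where $d_x=e+f$, $e\neq0$, $e_\infty=0$, and $y$ is in the completion of $H(e,f)$. The $g_e$ are invertible power series with $g_e(0)=\prod_\nu y_\nu^{e_\nu}$.
\end{prop}

\begin{proof}
Restriction to the fixed locus and the Chern character identify the completion of equivariant topological K-theory at a semisimple element with the completed cohomology of the fixed locus, equivariant for the centralizer \cite{FHT}. As $W$ is homogeneous, cohomology with supports in $\{\operatorname{Re}\Tr W\leq0\}$ is vanishing cycle cohomology. This gives the first claim. The source of a Hall product decomposes in the same way, with one summand for each splitting $d_x=e+f$. By \eqref{skew}, only the splittings with $e_\infty=0$ are needed.

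By the localization formula and the Riemann--Roch theorem, the Hall product on this summand is $m_{e,f}$ preceded by multiplication by a unit. The unit is obtained from
\[\prod_{x\in e,\ x'\in f}\zeta_{ij}(x,x')\,x'^{\,-c_{ij}}\]
by dividing each vanishing factor $1-t_\alpha x/x'$ or $1-x/x'$ by the corresponding additive weight. The same holds for the opposite product. Let $g_e$ be $z^eL_{e,f}$ times the ratio of the two units. The line bundle $L_{e,f}$ cancels the monomials, and the formula for $g_e(0)$ follows because the factors of $\prod y_\nu^{e_\nu}$ coming from pairs inside $e$ cancel.
\end{proof}

A \emph{cluster} is a connected component of $\Gamma_x$ with the vertex $\infty$ removed. It is \emph{attached} if an arrow joins it to $\infty$, and \emph{free} otherwise. By the independence of the parameters, an attached cluster is joined to $\infty$ through a single index $(i,l)$, and in case (b) through a single arrow. For a cluster $c$, let $\Gamma_c$ be $c$ together with $\infty$ if $c$ is attached, and $c$ itself otherwise. Let $d_c$ be its dimension vector. The fixed locus, its potential and the group $G(d_x)$ all split over the clusters.

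\begin{prop}\label{stab}
If $\Gamma_c$ has at least two vertices, then there is a $\theta$ which satisfies the hypotheses of Proposition \ref{vanish} for $(\Gamma_c,d_c)$.
\end{prop}

\begin{proof}
If $\Gamma_c$ has a sink, choose a generic $\theta$ which is positive on it. If it has a source, choose one which is negative on it. This covers the attached clusters in case (b). From now on assume that $\Gamma_c$ has neither. Then in every representation of the Jacobi algebra, $\omega$ commutes with all other arrows, where we put $\omega=0$ at $\infty$.

There is a cocharacter of $T$ with weight $2$ on $q$ and weight $-1$ on the parameters of all other arrows. It gives a height function $h$ on the vertices of $\Gamma_c$ such that $\omega$ raises $h$ by $2$ and every other arrow lowers it by $1$. Let $\overline h$ be the mean height of $d_c$, and put $\theta_0(e)=\sum e_\nu(\overline h-h(\nu))$. Let $\theta$ be an integral multiple of a small generic perturbation of $\theta_0$.

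Suppose that $M$ is a $\theta$-semistable representation of the Jacobi algebra whose dimension is at most $d_c$ and proportional to it. Then $M$ is $\theta_0$-semistable. Decompose $M$ into graded Jordan blocks for $\omega$. Suppose an arrow other than $\omega$ has a nonzero component from a block with heights $h_1,\dots,h_2$ to a block with heights $h_1',\dots,h_2'$. Since it commutes with $\omega$, we have $h_1'\leq h_1-1$ and $h_2'\leq h_2-1$. So these arrows strictly lower the mean height of blocks, and the blocks of lowest mean height form a subrepresentation.

By semistability all blocks have mean height $\overline h$, and so only $\omega$ acts nontrivially. Each block is then a direct summand of $M$, so its dimension is proportional to $d_c$ by genericity. The vertices of $\Gamma_c$ therefore form a single $\omega$-chain. Their heights have the same parity, so there are no other arrows. Thus $\Gamma_c$ has a sink, a contradiction.
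\end{proof}

\subsection{The support of the cocenter}

\begin{prop}\label{supp}
Under the hypotheses of Theorem \ref{thm3}, the admissible solutions of \eqref{bethe} form a finite reduced scheme, and $C_d(z)$ is its structure sheaf, placed in even degree.
\end{prop}

\begin{proof}
Let $x$ be a point in the support of $C_d(z)$, and let $N$ be the number of its free clusters.

\emph{Step 1: counting parameters.} Let $n_i$ be the number of indices $l$ such that $a_{il}$ is a root of color $i$ or, in case (a), $qa_{il}$ is such a root. Let $\Pi_i(\xi)$ be the product of $\xi-a_{il}$ over the other $w_i-n_i$ indices, multiplied by a new independent transcendental in case (a) and by $z_i$ in case (b). Up to constants, $\Pi_i$ enters \eqref{lhs} through the factor
\[\Pi_i(x)/\Pi_i(x/q)\ \text{ in case (a)},\qquad \Pi_i(x)\ \text{ in case (b)}.\]
We view $\Pi=(\Pi_i)$ as a point of the vector space $\mathcal P$ of tuples of polynomials of degrees at most $w_i-n_i$.

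Let $E_0$ be the field generated by the free parameters not used in $\Pi$, and let $E$ be the algebraic closure of $E_0(x)$. The coefficients of $\Pi$ are algebraically independent over $E_0$. The roots in attached clusters lie in $E_0$, and one root determines the others in its cluster, so $E$ has transcendence degree at most $N$ over $E_0$. Therefore:
\begin{itemize}
\item[$(*)$] every subvariety of $\mathcal P$ which is defined over $E$ and contains $\Pi$ has codimension at most $N$.
\end{itemize}
On the other hand, let $c$ be a free cluster. The relation of Proposition \ref{loc} with $e=d_c$ is multiplication by $1-g_e$. Since $x$ is in the support, we obtain $N$ equations
\begin{equation}\label{free}
\prod_{\nu\in c}y_\nu^{(d_c)_\nu}=1.
\end{equation}

\emph{Step 2: $\Gamma_x$ has no arrows.} It has no loops, since no parameter equals $1$. Suppose that $\Gamma_{c}$ has at least two vertices for some cluster $c$. Let $\mathcal V$ be the set of vertices of $c$ and of all free clusters. Evaluate $\Pi_i$ at $p$, and in case (a) also at $p/q$, for all $(i,p)\in\mathcal V$. These values are nonzero.

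The $n_i$ indices counted in Step 1 give roots of color $i$ in $n_i$ different attached clusters. So $\mathcal V$ has at most $v_i-\max(n_i-1,0)$ vertices of color $i$. By the bounds on $w$, we evaluate $\Pi_i$ at no more than $w_i-n_i+1$ points. Thus the evaluation map on $\mathcal P$ is surjective.

Let $\mathcal P^\circ$ be the open set where all these values are nonzero. It is a trivial affine bundle over the torus of values. The functions $y_\nu$ for $\nu\in\mathcal V$ are constant multiples of characters of this torus, and these characters are independent because $q$ is not a root of unity. So \eqref{free} cuts out of $\mathcal P^\circ$ a disjoint union of preimages of cosets of a subtorus of codimension $N$. By $(*)$, $\Pi$ is a generic point over $E$ of one component $Y$.

Take $\theta$ as in Proposition \ref{stab}. Scaling $y_\nu$ by $s^{\theta_\nu}$ for $\nu\in c$, and fixing the other $y_\nu$, preserves the equations \eqref{free}. After replacing $\theta$ by a multiple, this cocharacter lifts to the torus of values. Hence $Y$ has a $\C((s))$-point at which $\val y_\nu=\theta_\nu$ for all $\nu\in c$.

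At that point, consider the relations of Proposition \ref{loc} with $e$ supported on $c$, modulo the maximal ideal of $x$. They act only on the Thom--Sebastiani factor $H(d_c)$, and they have the form considered in Proposition \ref{vanish}. If $c$ is attached, the relations whose first part contains $\infty$ are obtained by reversing these, as in \eqref{skew}. By Proposition \ref{vanish}, they span the fiber of $H(d)$ at $x$.

Spanning this finite dimensional space is an open condition on $Y$, defined over $E$. It therefore holds at $\Pi$. By Nakayama's lemma $x$ is not in the support, a contradiction.

\emph{Step 3: the roots of each color are distinct.} The fixed locus is now a point, so the completion of $H(d)$ at $x$ is the completed local ring $\widehat\Lambda$, in even degree. Let $Q_i(\xi)$ be the monic polynomial whose zeros are the variables of color $i$. Put
\[Y_i(\xi)=-z_i\prod_{x'}\frac{\zeta_{ji}(x',\xi)}{\zeta_{ij}(\xi,x')},\]
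with the product over all variables, including $x_\infty$. This function is regular and invertible near the roots of color $i$, and its value at such a root is \eqref{lhs}.

By the localization formula, the twisted commutators in which $e$ is the $i$th basis vector are the sums
\[\sum_{Q_i(\xi)=0}\frac{\phi(\xi)\,(1-Y_i(\xi))}{Q_i'(\xi)},\qquad \phi\in\widehat\Lambda[\xi]/Q_i.\]
The residue pairing on $\widehat\Lambda[\xi]/Q_i$ is perfect. So at the point $x$, the polynomial $Q_i$ divides $1-Y_i$.

This gives the $N$ equations $Y_i(p)=1$, one for each vertex $(i,p)$. At a multiple root it also gives $Y_i'(p)=0$. These $N+1$ equations involve at most $2v_i$ values and first derivatives of $\Pi_i$ in case (a), and at most $v_i$ in case (b). By Hermite interpolation they cut out a locus of codimension $N+1$, contradicting $(*)$.

\emph{Step 4: conclusion.} Steps 2 and 3 show that $x$ is admissible. At any admissible point, Proposition \ref{loc} identifies the completion of $C_d(z)$ with the quotient of $\widehat\Lambda$ by the equations \eqref{bethe}, since each $g_e$ is a product of their left hand sides.

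By the interpolation used in Step 2, these equations have independent differentials in the directions of $\mathcal P$. The scheme of pairs consisting of a point of $\mathcal P$ and an admissible solution is therefore smooth of dimension $\dim\mathcal P$. In characteristic zero, its generic fiber over $\mathcal P$ is finite and reduced.
\end{proof}

\subsection{Counting the solutions}
Let $\theta_i=1$ for $i\in I$ and $\theta_\infty=-|v|$. This is generic for $d$. The semistable locus is the smooth variety $U$ of representations of $\Gamma$ with no nonzero subrepresentation supported on $I$. Let $\phi=\Tr W:U\to\C$.

\begin{prop}\label{euler}
The number of admissible solutions is $\chi(\phi^{-1}(0))-\chi(\phi^{-1}(1))$, where $\chi$ denotes the topological Euler characteristic.
\end{prop}

\begin{proof}
Give $k(z)$ the monomial valuation with $\val z_i=1$ for $i\in I$, and complete it. We claim that all roots of an admissible solution have valuation zero. Multiply the equations \eqref{bethe} over the set $S$ of roots of negative valuation. The factors from pairs inside $S$ cancel. Every other ratio $\zeta_{ji}/\zeta_{ij}$ has valuation zero, because $\Gamma$ is symmetric. So the product has valuation $|S|$, and $S$ is empty. The same argument applies to the roots of positive valuation.

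By Theorem \ref{thm1}(a) and Propositions \ref{disc} and \ref{supp}, the space $H^\theta(d)$ is even and its dimension is the number of solutions. By torus localization, this dimension is the Euler characteristic of the pair $(U,\{\operatorname{Re}\phi>0\})$. Scaling $\omega$ trivializes $\phi$ over $\C^*$, which gives the formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
The solutions are simple by Proposition \ref{supp}. It remains to evaluate the number in Proposition \ref{euler}.

(a) The function $\phi$ has weight one for the scaling of $\omega$. The scaling of all arrows has compact fixed locus in $U$, and all its limits at zero exist. Under these conditions, $[\phi^{-1}(1)]-[\phi^{-1}(0)]$ is the motivic vanishing cycle of $\phi$ \cite[Theorem B.1]{BBS}.

At a critical point, the image of $\omega$ is a subrepresentation supported on $I$, so $\omega=0$. The critical locus is therefore $M(v,w)$. The moment map is submersive there, so $\phi$ is locally a nondegenerate quadratic form in an even number of normal variables. Taking Euler characteristics gives $\chi(M(v,w))$.

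(b) We count points over a finite field with $\ell$ elements. For any of the stacks below, let $\mathsf N$ be the number of points where $\Tr W=0$ minus the number where $\Tr W=1$. This is the sum of a nontrivial additive character of $\Tr W$, so it is multiplicative on products.

Put $p(e)=\sum_{\alpha:i\to j}e_ie_j$, summed over the arrows of $Q$. Summing over $\omega$ first shows that the stack of representations of $\widetilde Q$ of dimension $e$ has $\mathsf N=\ell^{p(e)}s_e$, where $s_e$ is $\ell^{e\cdot e-p(e)}$ times the number of points of the stack of representations of the preprojective algebra. By \cite{Mo},
\[S(y):=\sum_es_ey^e=\operatorname{Exp}\Big(\frac{\ell}{\ell-1}\sum_{e\neq0}A_e(\ell)y^e\Big),\]
where $\operatorname{Exp}$ is the plethystic exponential.

The stack of all representations of $\Gamma$ of dimension $(v,1)$ has $\mathsf N=\ell^{2w\cdot v+p(v)}s_v$. Stratify it by the dimension $e$ of the largest subrepresentation supported on $I$, and put $f=v-e$. The stratum is an affine bundle stack of relative dimension $p(v)-p(e)-p(f)+w\cdot e$ over the product of the unframed stack and the variety $U_f$ for the dimension vector $(f,1)$. Hence
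\begin{align*}
\sum_f\ell^{-p(f)-w\cdot f}\,\mathsf N(U_f)\,y^f&=\frac{S(\ell^wy)}{S(y)}\\
&=\operatorname{Exp}\Big(\sum_{e\neq0}\ell\,\frac{\ell^{w\cdot e}-1}{\ell-1}A_e(\ell)y^e\Big).
\end{align*}
Thus $\mathsf N(U_f)$ is a polynomial in $\ell$. By Katz's theorem \cite{Ka}, its value at $\ell=1$ is $\chi(\phi^{-1}(0))-\chi(\phi^{-1}(1))$. At $\ell=1$ the right hand side is the product in the theorem.
\end{proof}

\end{document}
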